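\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\ov}{\overline}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Ta}{Tate}

\begin{document}

\title{A local intersection cohomology with duality\\ for real algebraic varieties}
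\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We construct a canonical self-dual complex of sheaves of $\Z/2$-vector spaces on the real points of any pure-dimensional real algebraic variety. It computes the cohomology of small resolutions, satisfies a middle support condition, and is local: near a point it depends only on the topology of complex conjugation near that point. This gives a local solution to a 1984 problem of Goresky and MacPherson. The recent solution of Hone uses summands of direct images from resolutions, and we show that the minimal such summand has neither of the last two properties. We also settle the problem of grading van Hamel's real intersection homology. It has a canonical self-dual filtration indexed by half-integers, and in general it has no self-dual grading by integers. The construction is a torsion-sensitive Deligne construction, in the spirit of Friedman, over a graded principal ideal domain.
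\end{abstract}

\section{Introduction}

The purpose of this paper is to give real algebraic varieties a Deligne sheaf. Like the classical one, it is built one stratum at a time, it is characterized by support conditions, and its duality is a consequence of that characterization. The new feature is that we work over a principal ideal domain and allow the truncations to remove only torsion. The rest of the complex is prescribed by the complexification of the variety.

Throughout, $\F=\Z/2$, and $X$ is a reduced separated scheme of finite type over $\R$ of pure dimension $n$. Complex conjugation on $X(\C)$ is denoted $\sigma$.

\paragraph{Background.}
The middle-perversity intersection cohomology of $X(\C)$ satisfies Poincar\'e duality and agrees with the cohomology of any small resolution \cite{GM2}. The same construction fails for $X(\R)$, which usually has strata of odd codimension. Goresky and MacPherson asked whether there is nevertheless a self-dual theory with coefficients in $\F$ for real algebraic varieties \cite[Problem 7]{GMP}. It cannot depend only on the space $X(\R)$: a figure eight can be normalized by one circle or by two.

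There have been three approaches. Van Hamel \cite{vH} applied equivariant localization to the intersection cohomology of $X(\C)$. He obtained a vector space $V(X)$ with a nonsingular pairing that is the total cohomology of the real locus of any small resolution. Localization forgets degrees, however, and the problem of grading $V(X)$ compatibly with duality and small resolutions remained open.

McCrory and Parusi\'nski \cite{MP1} defined graded groups by imposing conditions on semialgebraic chains. These have the small resolution property, but the same authors found a local obstruction that prevents them from being self-dual \cite{MP2}.

Most recently, Hone \cite{Ho} answered the question with a self-dual complex that occurs as a summand of the direct image of $\F$ from every resolution. It is a real version of the geometric extension of Hone and Williamson \cite{HW}, which is singled out by the Krull--Schmidt theorem. Complexes obtained in this way differ from intersection complexes in two basic respects. Their stalks can reach degree $n-1$ at an isolated singular point (Example \ref{E: veronese}), and their formation does not commute with restriction to Zariski open sets (Example \ref{E: nonlocal}). So it remained to find a theory that is both self-dual and local.

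\paragraph{Results.}
By a \emph{small resolution} we mean a proper birational morphism $f:\tilde X\to X$ over $\R$, with $\tilde X$ smooth, that is small on complex points. In Theorem \ref{T: main} we construct, without resolving singularities, a bounded constructible complex $\mc I_X$ of $\F$-vector spaces on $X(\R)$ with the following properties.

\begin{enumerate}
\item It is Verdier self-dual in dimension $n$, and it is the constant sheaf on the smooth locus.
\item It is canonically isomorphic to $Rf_*\F_{\tilde X(\R)}$ for every small resolution.
\item It satisfies $\dim\supp\mc H^i(\mc I_X)\leq n-2i$ for all $i$.
\item It is local and topological. Any $\sigma$-equivariant homeomorphism between open subsets of $X(\C)$ and $X'(\C)$ canonically identifies $\m I_X$ with $\mc I_{X'}$ over the real points of those subsets.
\end{enumerate}

The same construction solves the grading problem. For complete $X$, Theorem \ref{T: grading} gives $V(X)$ a canonical filtration indexed by $\half\Z$. Its graded pieces in degrees $a$ and $n-a$ are dual, and they are the cohomology groups of $\tilde X(\R)$ for every small resolution. Theorem \ref{T: odd} shows that the half-integers cannot be avoided, since there is a projective threefold for which $V(X)$ has odd dimension.

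Our notion of small resolution is the one for which van Hamel's theory is designed. A resolution can be small on real points without being small on complex points, and we make no claim about those.

\paragraph{The main technical idea.}
Friedman \cite{Fr} observed that, over a principal ideal domain, the truncations in the Deligne construction need not treat torsion and the rest of the cohomology alike. His torsion-tipped truncation lets chosen torsion survive one degree longer. This compensates for the shift that torsion undergoes in the universal coefficient theorem, and so restores duality. We push this idea further and separate the two truncations completely.

Van Hamel's localized complex $\mc T$ on $X(\R)$ is a module over $\F[t,t^{-1}]$, with $t$ of degree $1$. To recover degrees is to choose a lattice in $\mc T$ over the principal ideal domain $\F[t^{-1}]$. Any two lattices differ by torsion. So we build a lattice stratum by stratum: we push forward, keep the localization equal to $\mc T$, and discard the torsion above some degree $a$. On a stratum of codimension $c$, duality exchanges the cutoffs $a$ and $c-a$. The self-dual choice is $a=c/2$, and it becomes available on every stratum once we adjoin a square root $v$ of $t^{-1}$. Setting $v=0$ in the resulting lattice and keeping the integer degrees gives $\mc I_X$.

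Several other ingredients are borrowed. The localization functor and its properties are due to van Hamel \cite{vH} and, in greater generality, to Treumann \cite{Tr}. The support condition with half-integer degrees is that of Kashiwara's self-dual t-structure \cite{Ka}. Self-dual extensions across strata of odd codimension were studied by Banagl \cite{Ba}, and truncations that vary over the spectrum of a ring underlie perverse coherent sheaves \cite{AB}. Leslie and Lonergan \cite{LL} lift localized sheaves to graded ones under parity hypotheses, which we do not need.

\paragraph{Outline of the paper.}
Section \ref{S: algebra} introduces the coefficient rings, and Section \ref{S: trunc} the truncation. In Section \ref{S: lattices} we prove that every constructible periodic complex has a unique middle lattice, and that its formation commutes with duality. Section \ref{S: real} applies this to real varieties. Section \ref{S: examples} contains the examples.

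\paragraph{Prerequisites and assumptions.}
We use constructible sheaves and intersection cohomology over a field as in \cite{Bo,GM2,KS}, and equivariant derived categories as in \cite{BL}. Some of our complexes are unbounded. All spaces are locally compact and of finite cohomological dimension, so the usual derived functors and hypercohomology spectral sequences remain available; see \cite{Sp}.

\section{Algebraic preliminaries}\label{S: algebra}

Complexes are graded by $\half\Z$ and have differentials of degree $1$. Thus a complex of $\F$-vector spaces is the direct sum of its \emph{integer part} and a part in degrees $\half+\Z$. For $a\in\half\Z$ we put $M[a]^b=M^{a+b}$. We write $M\in D^{\leq a}$ if $H^b(M)=0$ for $b>a$, and define $D^{\geq a}$ similarly. There are no signs in characteristic two.

Let
\[
R=\F[v],\qquad K=\F[v,v^{-1}],\qquad \deg v=-\half ,
\]
regarded as differential graded (dg) algebras with zero differential. For a dg $R$-module $M$, write
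\[
M_K=M\otimes_RK,\qquad \ov M=M\otimes^L_R\F ,\qquad C(M)=\operatorname{cone}(M\to M_K).
\]
There is a distinguished triangle $M[\half]\xrightarrow{v}M\to\ov M\to M[\tfrac32]$. It shows that $\ov M=0$ when $v$ acts invertibly, and that
\begin{equation}\label{E: shift}
M\in D^{\geq a}\quad\Longrightarrow\quad\ov M\in D^{\geq a-3/2}.
\end{equation}

Since $v$ lowers degrees, the usual truncation $\tau_{\leq a}M$ is a dg submodule of $M$. The quotient $\tau_{>a}M$ lies in $D^{\geq a+1/2}$. Its cohomology is bounded below, hence is $v$-torsion, and so
\begin{equation}\label{E: only torsion}
(\tau_{\leq a}M)_K\cong M_K .
\end{equation}
Over $R$, then, truncation removes nothing but torsion.

The ring $R$ is a graded principal ideal domain. The cohomology of a dg module therefore has a free resolution of length one, and the dg module is quasi-isomorphic to its cohomology. If the cohomology is finitely generated we call $M$ \emph{perfect}. In that case $M$ is a finite sum of shifts of $R$ and of modules $R/(v^m)$, and inspection of these summands gives the next lemma.

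\begin{lemma}\label{L: perfect}
Let $M$ be a perfect dg $R$-module. Then $M\in D^{\leq a}$ if and only if $\ov M\in D^{\leq a}$. The cohomology of $C(M)$ is bounded below and is finite dimensional in each degree.
\end{lemma}

\section{Truncation of torsion}\label{S: trunc}

A \emph{stratified space} will be a locally compact Hausdorff space $Y$ with a finite partition into connected manifolds that is locally homeomorphic to a Whitney stratification of a semialgebraic set. We fix an integer $n\geq\dim Y$ and define the \emph{codimension} of a stratum $S$ to be $n-\dim S$. The strata of codimension zero need not be dense.

Let $\Lambda$ be $\F$, $R$ or $K$. By a \emph{$\Lambda$-complex} we mean an object of the derived category of sheaves of dg $\Lambda$-modules. It is \emph{constructible} if its cohomology sheaves are locally constant on strata and the total cohomology of each stalk is finitely generated over $\Lambda$. We use the same word for the restriction of such a complex to an open set. If $\omega_Y$ is the dualizing complex over $\F$, we put
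\[
\mc D\mc M=R\mc Hom_\Lambda(\mc M,\omega_Y\otimes_\F\Lambda)[-n].
\]
The shift is chosen so that the constant sheaf on an $n$-manifold is self-dual.

\begin{lemma}\label{L: constructible}
Let $j$ be the inclusion of an open union of strata and $i$ the inclusion of a stratum. The functors $Rj_*$, $i^!$ and $\mc D$ preserve constructibility. On constructible complexes they commute with $\mc M\mapsto\mc M_K$ and with $\mc M\mapsto\ov{\mc M}$, and $\mc D\mc D\cong\mathrm{id}$.
\end{lemma}

\begin{proof}
Local constancy along strata follows from the local product structure, as in \cite[Section V.3]{Bo}. The other assertions are also local, so we may assume that $Y$ is triangulated compatibly with its strata. A constructible complex is constant, with perfect value, on each open simplex. It is therefore built by finitely many cones and shifts from complexes $\mc A\otimes_\F\Lambda$, where $\mc A$ is the constant sheaf $\F$ on an open simplex, extended by zero. Such a complex is both the sum and the product of shifts of $\mc A$, and the functors in question have finite cohomological amplitude. So on $\mc A\otimes\Lambda$ they are obtained from the functors over $\F$ by tensoring with $\Lambda$, and the assertions follow from the standard ones over a field.
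\end{proof}

\begin{definition}
Let $i:Z\hookrightarrow Y$ be a closed union of strata of one dimension, and let $a\in\half\Z$. For an $R$-complex $\mc Q$, define $\mathfrak t^Z_{\leq a}\mc Q$ by the distinguished triangle
\[
\mathfrak t^Z_{\leq a}\mc Q\longrightarrow\mc Q\longrightarrow i_*\tau_{>a}i^*\mc Q\xrightarrow{+1}.
\]
\end{definition}

The following lemma contains the degree count on which duality depends.

\begin{lemma}\label{L: trunc}
Let $\mc M=\mathfrak t^Z_{\leq a}\mc Q$.
\begin{enumerate}
\item The map $\mc M\to\mc Q$ is an isomorphism off $Z$ and induces $\mc M_K\cong\mc Q_K$. Also $i^*\mc M\cong\tau_{\leq a}i^*\mc Q$.
\item Suppose that the cohomology sheaves of $i^*\mc Q$ are locally constant and finite dimensional, and that $v$ acts bijectively on them in all sufficiently low degrees. Then $i^*\mc M$ is constructible.
\item If $v$ acts invertibly on $i^!\mc Q$, then $i^!\ov{\mc M}\in D^{\geq a}$.
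\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from the definition and \eqref{E: only torsion}. In the second, the cohomology of a stalk of $i^*\mc M$ vanishes above degree $a$, and $v$ is surjective in low degrees. So it is generated by finitely many graded pieces, each of finite dimension.

For the third, apply $i^!$ to the defining triangle and reduce modulo $v$. The middle term vanishes, so
\[
i^!\ov{\mc M}\cong\ov{\tau_{>a}i^*\mc Q}\,[-1].
\]
By \eqref{E: shift}, this has cohomology only in degrees at least $(a+\half)-\tfrac32+1=a$.
\end{proof}

\section{Deligne lattices}\label{S: lattices}

Fix a constructible $K$-complex $\mc T$ on $Y$. A \emph{lattice} in $\mc T$ is an $R$-complex $\mc M$, constructible for some stratification of $Y$, together with an isomorphism $\mc M_K\cong\mc T$. We define a particular lattice, characterize it by axioms, and deduce duality.

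\subsection{The definition}

Let $Z_c$ be the union of the strata of codimension $c$, and $U_c$ the union of those of codimension less than $c$. Thus $U_0=\emptyset$ and $U_{n+1}=Y$. Write $j:U_c\hookrightarrow U_{c+1}$ and $i:Z_c\hookrightarrow U_{c+1}$.

\begin{definition}\label{D: lattice}
We define lattices $\ms P_c$ in $\mc T|_{U_c}$ inductively, beginning with the zero complex on the empty set. Given $\ms P_c$, the isomorphism $(\ms P_c)_K\cong\mc T|_{U_c}$ gives a map $\mc T|_{U_c}\to C(\ms P_c)$. Complete its adjoint to a distinguished triangle
\begin{equation}\label{E: Q}
\mc Q\longrightarrow\mc T|_{U_{c+1}}\longrightarrow Rj_*C(\ms P_c)\xrightarrow{+1},
\end{equation}
and put
\[
\ms P_{c+1}=\mathfrak t^{Z_c}_{\leq c/2}\,\mc Q .
\]
The \emph{Deligne lattice} of $\mc T$ is $\ms P(\mc T)=\ms P_{n+1}$.
\end{definition}

We verify in Proposition \ref{P: existence} that $\ms P_{c+1}$ is again a lattice. The complex $\mc Q$ is the homotopy fiber product of $\mc T$ and $Rj_*\ms P_c$ over $Rj_*j^*\mc T$. It plays the role of the pushforward in the classical construction.

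\subsection{Axiomatics and constructibility}

We say that a constructible $\F$-complex $\mc A$ satisfies the \emph{support condition} if
\begin{equation}\label{E: support}
\dim\supp\mc H^a(\mc A)\leq n-2a\qquad\text{for all }a\in\half\Z .
\end{equation}
Supports are closed, and the empty set has dimension $-\infty$. The condition does not mention a stratification. If $\mc A$ is constructible for a given one, it says that $i^*\mc A\in D^{\leq c/2}$ on each stratum of codimension $c$. On such a stratum $\mc H^a(i^*\mc D\mc A)$ is dual to $\mc H^{c-a}(i^!\mc A)$. So $\mc D\mc A$ satisfies the support condition exactly when $i^!\mc A\in D^{\geq c/2}$ on each stratum.

\begin{definition}
A lattice $\mc M$ in $\mc T$ is a \emph{middle lattice} if both $\ov{\mc M}$ and $\mc D\ov{\mc M}$ satisfy the support condition.
\end{definition}

\begin{proposition}\label{P: existence}
$\ms P(\mc T)$ is a middle lattice in $\mc T$, constructible for the same stratification as $\mc T$.
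\end{proposition}

\begin{proof}
Assume this for $\ms P_c$ over $U_c$. Restricting \eqref{E: Q} to $U_c$ shows that $\mc Q$, and hence $\ms P_{c+1}$, extends $\ms P_c$.

By Lemma \ref{L: constructible}, $Rj_*\ms P_c$ is constructible and $Rj_*C(\ms P_c)\cong C(Rj_*\ms P_c)$. By Lemma \ref{L: perfect}, the cohomology of this last complex is bounded below and has finite dimensional stalks in each degree. It is also locally constant on strata. The triangle \eqref{E: Q} now shows that the cohomology sheaves of $i^*\mc Q$ are locally constant and finite dimensional, and that $\mc Q\to\mc T$ is an isomorphism on cohomology in all sufficiently low degrees. In particular $\mc Q_K\cong\mc T$ over $U_{c+1}$. By parts (1) and (2) of Lemma \ref{L: trunc}, $\ms P_{c+1}$ is a lattice and $i^*\ms P_{c+1}\in D^{\leq c/2}$. By Lemma \ref{L: perfect}, the same bound holds modulo $v$.

Finally, $i^!Rj_*=0$, so $i^!\mc Q\cong i^!\mc T$, on which $v$ acts invertibly. Part (3) of Lemma \ref{L: trunc} gives $i^!\ov{\ms P_{c+1}}\in D^{\geq c/2}$.
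\end{proof}

\begin{remark}\label{R: even}
Put $u=v^2$. Suppose that every stratum has even codimension and that $\mc T$ is obtained by extension of scalars from a $\Z$-graded complex over $\F[u,u^{-1}]$. Then the construction can be carried out with $\Z$-graded complexes over $\F[u]$. The count in Lemma \ref{L: trunc}(3) becomes $(a+1)-2+1=a$, and nothing else changes. Extending scalars to $R$ gives a middle lattice in $\mc T$.
\end{remark}

\subsection{Vanishing results}

In this subsection the two complexes may be constructible for different stratifications, with no common refinement. This is what will give topological invariance.

\begin{lemma}\label{L: vanishing}
Let $\mc A$ and $\mc B$ be constructible $\F$-complexes such that $\mc A$ and $\mc D\mc B$ satisfy the support condition. Then $\RHom(\mc A,\mc B)\in D^{\geq0}$.
\end{lemma}

\begin{proof}
By biduality and adjunction,
\[
\RHom(\mc A,\mc B)\cong\RHom(\mc A\otimes\mc D\mc B,\omega_Y)[-n]\cong\Hom\bigl(R\Gamma_c(Y;\mc A\otimes\mc D\mc B),\F\bigr)[-n].
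\]
The cohomology sheaves of $\mc A\otimes\mc D\mc B$ are sums of the sheaves $\mc H^a(\mc A)\otimes\mc H^b(\mc D\mc B)$, placed in degree $a+b$. Such a sheaf is supported on a closed union of strata, of one stratification or the other, of dimension at most
\[
n-2\max(a,b)\leq n-a-b .
\]
Its compactly supported cohomology vanishes above that dimension. The hypercohomology spectral sequence gives $R\Gamma_c(Y;\mc A\otimes\mc D\mc B)\in D^{\leq n}$, and the lemma follows.
\end{proof}

\begin{proposition}\label{P: rigid}
Let $\mc M$ and $\mc N$ be constructible $R$-complexes such that $\ov{\mc M}$ and $\mc D\ov{\mc N}$ satisfy the support condition. Then localization is a bijection
\[
\Hom_R(\mc M,\mc N)\longrightarrow\Hom_K(\mc M_K,\mc N_K).
\]
\end{proposition}

\begin{proof}
The target is $\Hom_R(\mc M,\mc N_K)$. So it suffices to show that $\RHom_R(\mc M,\mc C)\in D^{\geq1/2}$, where $\mc C=C(\mc N)$.

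For each $m\geq1$, the map $\mc N\to\mc N_K$ factors through $v^m:\mc N\to\mc N[-m/2]$. The octahedral axiom gives a distinguished triangle
\[
\operatorname{cone}(v^m)\longrightarrow\mc C\longrightarrow\mc C[-m/2]\xrightarrow{+1}.
\]
The complex $\mc M$ is bounded above, and $\mc C$ is bounded below by Lemma \ref{L: perfect}. Hence $\RHom_R(\mc M,\mc C[-m/2])\in D^{\geq1/2}$ when $m$ is large. The cone of $v^m$ is an iterated extension of the complexes $\ov{\mc N}[-s/2]$ with $1\leq s\leq m$, and by Lemma \ref{L: vanishing}
\[
\RHom_R(\mc M,\ov{\mc N}[-s/2])\cong\RHom_\F(\ov{\mc M},\ov{\mc N})[-s/2]\in D^{\geq s/2}.\qedhere
\]
\end{proof}

\subsection{Duality}

\begin{theorem}\label{T: lattice}
Every constructible $K$-complex $\mc T$ has a middle lattice $\ms P(\mc T)$, and any two are isomorphic by a unique isomorphism that induces the identity of $\mc T$. The assignment $\mc T\mapsto\ms P(\mc T)$ is a functor. It is independent of the stratification and commutes with restriction to open sets. There is a natural isomorphism
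\[
\mc D\ms P(\mc T)\cong\ms P(\mc D\mc T).
\]
\end{theorem}

\begin{proof}
Existence is Proposition \ref{P: existence}. By Proposition \ref{P: rigid}, every map of $K$-complexes lifts uniquely to a map between any middle lattices in them. This gives uniqueness and functoriality. The restriction of a middle lattice to an open set is a middle lattice. By Lemma \ref{L: constructible}, $\mc D\ms P(\mc T)$ is a lattice in $\mc D\mc T$ whose reduction is $\mc D\ov{\ms P(\mc T)}$. The axioms are symmetric under $\mc D$, so it is a middle lattice.
\end{proof}

\section{Real algebraic varieties}\label{S: real}

\subsection{The localized complex}

We recall the localization functor of \cite{vH,Tr}, in a form suited to our coefficients. Let $G=\{1,\sigma\}$. For a bounded complex $B$ of $\F[G]$-modules, or of sheaves of such, put
\[
\Ta(B)=B\otimes_\F K\quad\text{with differential}\quad d+v^{-2}(1+\sigma).
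\]
This is the usual complex for Tate cohomology, with $t=v^{-2}$ and scalars extended to $K$. The functor $\Ta$ preserves quasi-isomorphisms and triangles. It takes $\F[G]$ to an acyclic complex, and so it annihilates every bounded complex of sheaves whose stalks are quasi-isomorphic to bounded complexes of free $\F[G]$-modules.

Let $\iota:X(\R)\hookrightarrow X(\C)$ be the inclusion. For a bounded $G$-equivariant semialgebraically constructible complex $\mc A$ on $X(\C)$, define
\[
\Sm(\mc A)=\Ta(\iota^*\mc A).
\]
This is a constructible $K$-complex on $X(\R)$. Evidently $\Sm(\F)=K$, and $\Sm$ commutes with equivariant pullback.

\begin{lemma}\label{L: Smith}
The functor $\Sm$ commutes with Verdier duality, and with direct image along proper morphisms defined over $\R$.
\end{lemma}

\begin{proof}
Let $W$ be an invariant locally closed semialgebraic set on which $G$ acts freely. An equivariant triangulation filters $R\Gamma_c(W;\mc A)$ by induced complexes, so it is quasi-isomorphic to a bounded complex of free $\F[G]$-modules. By duality the same holds for $R\Gamma(W;\mc A)$.

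Let $f:X'\to X$ be proper and let $\mc A$ be a complex on $X'(\C)$. Restriction to real points gives a map $\iota^*Rf_*\mc A\to Rf_*\iota'^*\mc A$. Up to shift, the stalk of its cone at $x$ is $R\Gamma_c(f^{-1}(x)-X'(\R);\mc A)$, so $\Ta$ makes this map an isomorphism. Moreover $\Ta$ commutes with $Rf_*$ on real points, as one sees from a bounded soft resolution.

Up to shift, the stalk of the cone of $\iota^!\mc A\to\iota^*\mc A$ is $R\Gamma(N-X(\R);\mc A)$ for a small invariant conical neighborhood $N$. So $\Ta(\iota^!\mc A)\cong\Sm(\mc A)$. Duality exchanges $\iota^*$ and $\iota^!$. Finally, if $\omega$ is a bounded injective dualizing complex on $X(\R)$, then $\mc Hom_K(\Ta B,\omega\otimes K)$ and $\Ta\mc Hom(B,\omega)$ are the same complex. The first computes the derived functor because $\omega\otimes K$ is coinduced from $\omega$.
\end{proof}

Let $\mc{IC}_X$ be the middle-perversity Deligne sheaf of $X(\C)$ with coefficients in $\F$, indexed so that it is the constant sheaf in degree zero on the smooth locus. Its construction is $G$-equivariant. By \cite{GM2}, it is self-dual in dimension $2n$, it is a topological invariant, and it is the direct image of $\F$ from any small resolution. These isomorphisms are determined by their restrictions to a dense open set, so they are $G$-invariant. There are no negative extensions between perverse sheaves, so they lift uniquely to the equivariant derived category.

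Put $\mc T_X=\Sm(\mc{IC}_X)$. Multiplication by powers of $v$ identifies all shifts of a $K$-complex, so Lemma \ref{L: Smith} gives a canonical isomorphism
\begin{equation}\label{E: T dual}
\mc T_X\cong\mc D\mc T_X .
\end{equation}

\subsection{The real intersection complex}

\begin{definition}
Let $\ms P_X=\ms P(\mc T_X)$, formed with $n=\dim X$. The \emph{real intersection complex} $\mc I_X$ is the integer part of $\ov{\ms P_X}$. We write
\[
IH^i(X(\R))=\HH^i(X(\R);\mc I_X).
\]
\end{definition}

Thus $\mc I_X$ is an ordinary bounded constructible complex of sheaves of $\F$-vector spaces.

\begin{theorem}\label{T: main}
The complex $\mc I_X$ has the following properties, and all the isomorphisms in them are canonical.
\begin{enumerate}
\item $\mc I_X\cong\mc D\mc I_X$. Hence $IH^i(X(\R))$ is dual to $IH_c^{n-i}(X(\R))$.
\item $\dim\supp\mc H^i(\mc I_X)\leq n-2i$ for all $i$.
\item Let $\phi:W\to W'$ be a $\sigma$-equivariant homeomorphism between invariant open subsets of $X(\C)$ and $X'(\C)$. Then $\mc I_X\cong\phi^*\mc I_{X'}$ over $W\cap X(\R)$.
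\item If $g:X'\to X$ is smooth of constant relative dimension, then $\mc I_{X'}\cong g^*\mc I_X$.
\item If $f:\tilde X\to X$ is a small resolution, then $\ms P_X\cong Rf_*\F_{\tilde X(\R)}\otimes R$ and $\mc I_X\cong Rf_*\F_{\tilde X(\R)}$. In particular, $\mc I_X$ is the constant sheaf over the smooth locus.
\item Cap product with the fundamental class factors as
\[
H^i(X(\R);\F)\to IH^i(X(\R))\to H^{BM}_{n-i}(X(\R);\F).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Theorem \ref{T: lattice} and \eqref{E: T dual} give $\ms P_X\cong\mc D\ms P_X$, and hence $\ov{\ms P_X}\cong\mc D\ov{\ms P_X}$. As $n$ is an integer, $\mc D$ preserves integer parts.

(2) This is the support condition for $\ov{\ms P_X}$.

(3) The topological invariance of $\mc{IC}$ gives $\mc T_X\cong\phi^*\mc T_{X'}$ over $W\cap X(\R)$. Both $\ms P_X$ and $\phi^*\ms P_{X'}$ are middle lattices in this complex, and Theorem \ref{T: lattice} applies whether or not their stratifications are related.

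(4) Let $e$ be the relative dimension. We have $\mc{IC}_{X'}\cong g^*\mc{IC}_X$, so $g^*\ms P_X$ is a lattice in $\mc T_{X'}$. On real points $g$ is locally a projection with fiber $\R^e$. So $g^*$ commutes with our shifted duality and raises dimensions of supports by at most $e$. Thus $g^*\ms P_X$ is a middle lattice.

(5) Put $\mc A=Rf_*\F_{\tilde X(\R)}$. Since $\mc{IC}_X\cong Rf_*\F_{\tilde X(\C)}$, Lemma \ref{L: Smith} gives $\mc T_X\cong\mc A\otimes K$. So $\mc A\otimes R$ is a lattice in $\mc T_X$ with reduction $\mc A$.

If $\mc H^a(\mc A)_x\neq0$, then the real fiber over $x$ has dimension at least $a$, so the complex fiber has complex dimension at least $a$. By smallness, such points lie in a closed subvariety of dimension at most $n-2a$. Its real locus has at most that dimension. So $\mc A$ satisfies the support condition. Since $f$ is proper and $\tilde X(\R)$ is an $n$-manifold, $\mc D\mc A\cong\mc A$. Therefore $\mc A\otimes R$ is the middle lattice. For the last assertion, apply this to the identity map of the smooth locus and use (3).

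(6) The equivariant map $\F\to\mc{IC}_X$ gives $K\to\mc T_X$. The constant sheaf $\F$ on $X(\R)$ satisfies the support condition, so Proposition \ref{P: rigid} lifts this map uniquely to $R\to\ms P_X$. Reduction gives $\F\to\mc I_X$, and its dual is a map $\mc I_X\to\omega[-n]$. The composition is a class in $H_n^{BM}(X(\R);\F)$. Both maps are isomorphisms over the smooth locus, so there the class restricts to the fundamental class. The singular locus has dimension less than $n$, and so the class is determined by this restriction.
\end{proof}

Parts (3) and (5) have a consequence that can be stated without any intersection cohomology. Localization alone gives it only for the sum of the Betti numbers.

\begin{corollary}
Let $\tilde X\to X$ and $\tilde X'\to X'$ be small resolutions, and suppose that $X(\C)$ and $X'(\C)$ are $\sigma$-equivariantly homeomorphic. Then $H^i(\tilde X(\R);\F)\cong H^i(\tilde X'(\R);\F)$ for every $i$. The same holds for the real fibers over corresponding real points.
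\end{corollary}

\subsection{Grading van Hamel's theory}

Suppose now that $X$ is complete. In our notation, van Hamel's group is
\[
V(X)=\HH^0(X(\R);\mc T_X).
\]
By Lemma \ref{L: Smith} it is the Tate cohomology of $R\Gamma(X(\C);\mc{IC}_X)$, which is the equivariant intersection cohomology of $X(\C)$ in any large degree. Powers of $v$ identify every $\HH^a(X(\R);\mc T_X)$ with $V(X)$. For $a\in\half\Z$, define
\[
F^aV(X)=\operatorname{im}\bigl(\HH^a(X(\R);\ms P_X)\to V(X)\bigr),\qquad V^a(X)=F^a/F^{a+1/2}.
\]

\begin{theorem}\label{T: grading}
Let $X$ be complete. The subspaces $F^aV(X)$ form a decreasing filtration that depends only on the equivariant homeomorphism type of $X(\C)$. Moreover:
\begin{enumerate}
\item $F^0V(X)=V(X)$, and $F^aV(X)=0$ for $a>n$.
\item The pairing on $V(X)$ given by \eqref{E: T dual} induces nonsingular pairings $V^a(X)\otimes V^{n-a}(X)\to\F$.
\item For every small resolution, the isomorphism $V(X)\cong H^*(\tilde X(\R);\F)$ takes $F^a$ to the classes of degree at least $a$. So $V^a(X)\cong H^a(\tilde X(\R);\F)$.
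\item If $\mc T_X$ is constructible for a stratification with only even codimensions, then $V^a(X)=0$ for $a\notin\Z$. This holds, for example, if $n$ is even and the singularities are isolated.
\end{enumerate}
\end{theorem}

\begin{proof}
As $X(\R)$ is compact, $P=R\Gamma(X(\R);\ms P_X)$ is a perfect dg $R$-module with $P_K\cong R\Gamma(X(\R);\mc T_X)$. Let $L$ be the quotient of $H^*(P)$ by its torsion. It is a free graded $R$-module, $F^aV(X)\cong L^a$, and the inclusion of $F^{a+1/2}$ in $F^a$ is multiplication by $v$. So the filtration is finite and exhaustive, and $V^a(X)=(L/vL)^a$. Invariance follows as in Theorem \ref{T: main}(3).

The self-duality of $\ms P_X$ gives $P\cong\RHom_R(P,R)[-n]$. In the universal coefficient sequence the Ext term is torsion and the Hom term is free. Hence $L\cong\Hom_R(L,R)[-n]$. This pairing localizes to the one on $V(X)$, and its reduction modulo $v$ gives (2).

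The space $V^a(X)$ is a subquotient of $\HH^a(X(\R);\ov{\ms P_X})$. This vanishes for $a<0$, by Lemma \ref{L: vanishing} with $\mc A=\F$. Together with (2), this proves (1). Statement (3) follows from Theorem \ref{T: main}(5). In the situation of (4), Remark \ref{R: even} and uniqueness show that $L$ is extended from a $\Z$-graded module over $\F[v^2]$, so its generators have integer degrees.
\end{proof}

\section{Examples}\label{S: examples}

\subsection{Half-integers are necessary}

Let $B=\PP^2\times\PP^1$, with coordinates $(x_0:x_1:x_2)$ and $(s_0:s_1)$. Consider the divisors
\[
D_1=\{x_0=0\},\qquad D_2=\{s_0=0\},\qquad D_3=\{x_1s_1+x_2s_0=0\}.
\]
Their sum $D$ has bidegree $(2,2)$ and simple normal crossings. Let $X$ be the double cover
\[
w^2=x_0s_0(x_1s_1+x_2s_0)
\]
of $B$. It is a projective threefold defined over $\R$.

\begin{theorem}\label{T: odd}
For this threefold, $V(X)$ has odd dimension. So $V(X)$ has no grading or filtration by integers whose pieces in degrees $i$ and $3-i$ are dual, and $V^{3/2}(X)\neq0$.
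\end{theorem}

\begin{proof}
The spectral sequence for Tate cohomology starts from $IH^*(X(\C);\F)\otimes K$, and each differential lowers the rank over $K$ by an even number. It therefore suffices to show that the Euler characteristic of $IH^*(X(\C);\F)$ is odd. We compute it as the sum over strata of the Euler characteristic of the stratum times that of the stalk of $\mc{IC}_X$.

\emph{The smooth locus.} The divisors $D_1,D_2,D_3$ are $\PP^1\times\PP^1$, $\PP^2$ and the blowup of $\PP^2$ at a point, with Euler characteristics $4,3,4$. Each pair meets in a copy of $\PP^1$, and there is exactly one triple point. So $\chi(D)=11-6+1=6=\chi(B)$, while the smooth locus of $D$ has Euler characteristic $11-2\cdot6+3=2$. The smooth locus of $X(\C)$ contributes $2\chi(B-D)+2=2$.

\emph{The double curves.} Away from the triple point, the link of a double curve is $\R P^3$. The stalk is $H^{\leq1}(\R P^3;\F)$, so these strata contribute $0$.

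\emph{The triple point.} Here $X(\C)$ is locally $\{w^2=xyz\}=\C^3/\Gamma$, where $\Gamma\cong(\Z/2)^2$ is the group of diagonal sign changes of determinant one. The stalk is $IH^{\leq2}(L;\F)$ with $L=S^5/\Gamma$. The singular set of $L$ consists of three circles. If $j:U\hookrightarrow L$ is its complement, the Deligne sheaf of $L$ is $\tau_{\leq1}Rj_*\F$.

The universal cover of $U$ is the complement of three circles in $S^5$, which is $2$-connected. So $H^i(U;\F)=H^i(\Gamma;\F)$ for $i\leq2$. It follows that $IH^0(L)$ and $IH^1(L)$ have dimensions $1$ and $2$. The group $IH^2(L)$ is the kernel of the restriction from $H^2(U)$ to the three transverse copies of $\R P^3$. This is the restriction from $H^2(\Gamma)$ to the three subgroups of order two. It is injective, because a quadratic form $\alpha x^2+\beta xy+\gamma y^2$ over $\F$ that vanishes at $(1,0)$, $(0,1)$ and $(1,1)$ is zero. So $IH^2(L)=0$, and the triple point contributes $1-2=-1$.

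The total is $2+0-1=1$. The last assertion of the theorem follows from Theorem \ref{T: grading}(2).
\end{proof}

\subsection{Comparison with summands of resolutions}

Let $f:\tilde X\to X$ be any resolution, and decompose $Rf_*\F_{\tilde X(\R)}$ into indecomposable complexes. Discard those whose support has dimension less than $n$, and call what remains the \emph{generic summand}. This is the real analogue of the construction of \cite{HW}. We first compute $\mc I_X$ in a case where it differs from the generic summand.

\begin{example}\label{E: cone}
Let $X$ be the cone $xy=z^2$, so $X(\C)=\C^2/\pm1$. Its link is $L=\R P^3$. The real link consists of two circles, the images of the unit circles in $\R^2$ and $i\R^2$. Let $e_1,e_2$ and $a_1,a_2$ generate their cohomology in degrees $0$ and $1$. If $j$ is the inclusion of the smooth real locus, the stalk $N$ of $Rj_*R$ at the vertex is free on these four classes.

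The stalk $T$ of $\mc T_X$ is $\Ta(\tau_{\leq1}R\Gamma(L;\F))$, which has rank at most two. It contains the unit and the class of the equivariant double cover $S^3\to L$. This cover is nontrivial over both circles. Conjugation acts trivially on its fibers over the first circle and nontrivially over the second. So the two classes map to
\[
e_1+e_2\qquad\text{and}\qquad a_1+a_2+v^{-2}e_2
\]
in $N_K$. Thus $T$ injects into $N_K$, and $T\cap N$ is the direct summand of $N$ generated by the degree zero classes $e_1+e_2$ and $e_2+v^2(a_1+a_2)$.

By \eqref{E: Q}, the remaining cohomology of the stalk of $\mc Q$ is $(N_K/(N+T))[-1]$. It lies in degrees at least $5/2$ and is removed by the truncation. So the stalk of $\ms P_X$ is $T\cap N$, and its reduction maps isomorphically onto the span of $e_1$ and $e_2$. Hence $\mc I_X$ is the sheaf $j_*\F$, which separates the two halves of the cone. It is not a summand of the direct image from the minimal resolution, whose real exceptional fiber is connected.
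\end{example}

\begin{example}\label{E: veronese}
The generic summand need not satisfy the support condition. Let $X=\mathbb A^n/\pm1$ with $n\geq3$, resolved by the total space of $\mc O(-2)$ over $\PP^{n-1}$. The real locus of the resolution is a trivial line bundle over $\R P^{n-1}$. The map from the costalk to the stalk of $Rf_*\F$ at the vertex is multiplication by the first Stiefel--Whitney class of this bundle, which is zero. So no summand is supported at the vertex. The generic summand is all of $Rf_*\F$, and its stalk is nonzero in degree $n-1>n/2$.
\end{example}

\begin{example}\label{E: nonlocal}
The generic summand is not local. On $\PP^2\times\mathbb A^1$, with coordinates $(x:y:z)$ and $s$, put $q=y^4+z^4$ and $h=x^2-sy^2$. The curve $q=h=0$ is smooth and has no real points. Let $\tilde X$ be its blowup, so that $\tilde X(\R)=\R P^2\times\R$. The quartic $q$ and the products of $h$ with the six quadratic monomials define a proper morphism $\tilde X\to\PP^6\times\mathbb A^1$. It is birational onto its image $X$.

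On real points, $f:\tilde X\to X$ collapses each conic $h=0$ to a point and is otherwise injective. These image points form a line $Z$ with coordinate $s$. For $s<0$ the conic is a single point. For $s>0$ it is a pair of lines in $\R P^2$, whose mod $2$ intersection matrix has all entries $1$.

Since this matrix has rank one, over $s>0$ a summand of $Rf_*\F$ supported on $Z$ has stalks of total dimension at most one. A summand $\F_Z[-1]$ does split off there, through the Gysin and restriction maps of one of the two families of lines. So for the Zariski open set $\{s\neq0\}$ of $X$, the sheaf $\mc H^1$ of the generic summand has rank one along the positive half of $Z$.

Over all of $X$, let $\mc J$ be the sum of the discarded summands. It is supported on $Z$, and it is self-dual by the Krull--Schmidt theorem. As $n=3$, its stalk and costalk at a point have opposite Euler characteristics. Their difference is the sum of the Euler characteristics of the nearby stalks on the two sides, so that sum is even. Now $\mc J$ vanishes for $s<0$. Hence its stalks for $s>0$ have even dimension, and so they vanish too. For $X$ itself, then, $\mc H^1$ of the generic summand has rank two along the positive half of $Z$.
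\end{example}

\end{document}
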